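\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\Pri}{\mathcal P}
\newcommand{\DD}{\mathfrak D}
\newcommand{\SSS}{\mathfrak S}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf u}
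\newcommand{\bv}{\mathbf v}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}

\begin{document}

\title{Zaremba's conjecture over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We look for fractions with a prescribed denominator and bounded partial quotients over a number field $K$. When $K$ has infinitely many units, we prove Zaremba's conjecture for every denominator, provided the weights given to the infinite places can be split into two equal halves. This includes the usual unweighted problem over all real quadratic fields and all fields of degree divisible by four. Over an arbitrary number field, we prove the unweighted conjecture for almost all denominators, with a power saving and with nearly as many numerators as possible. The conjecture for every Gaussian denominator remains open.
\end{abstract}

\maketitle

\section{Introduction}
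We first recall a few steps in the history of the problem. In 1972, S. K. Zaremba \cite{Za} conjectured that every positive integer is the denominator of a reduced fraction whose partial quotients are bounded by an absolute constant. In 2014, J. Bourgain and A. Kontorovich \cite{BK} proved this for a set of integers of density one. S. Huang \cite{Hu} lowered their bound to $5$, and a power saving for the number of exceptions was obtained in \cite{MOW}. In 2026, I. Shkredov \cite{Sh} and X. Zhang \cite{Zh} announced a proof for all integers. We do not use these two preprints.

For A. Hurwitz's continued fractions over the Gaussian integers, the conjecture was stated by G. Gonz\'alez Robert, M. Hussain and N. Shulga \cite{GHS}, who proved it for the powers of a few small numbers. J. Lee \cite{Le} stated it for other imaginary quadratic fields. The published results known to us concern either $\Q$ or such special denominators.
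\smallskip

Most number fields have no Euclidean algorithm, but the lattice approach of N. Chevallier \cite{Ch} shows how to formulate the problem without one. He takes as convergents of $\xi\in\C$ all its best approximations $p_n/q_n$, which are the minimal vectors of a Gauss lattice, and proves
\begin{equation}\label{eq:ch}
\frac12\le |q_{n+1}|\,|q_n\xi-p_n|\le \frac{\sqrt2}{3-\sqrt3}.
\end{equation}
So the ratios $|q_{n+1}/q_n|$ are bounded exactly when the products $|q_n|\,|q_n\xi-p_n|$ are bounded below. The second condition makes sense in general.

Let $K$ be a number field of degree $d$ and $\OO$ its ring of integers. Let $V=\prod_vK_v$ be the product of its archimedean completions and put $d_v=[K_v:\R]$. A \emph{weight} is a family $w=(w_v)$ of positive numbers with $\sum_v d_vw_v=d$. For $z\in V$ we put
\[
\|z\|=\max_v|z_v|^{1/w_v}.
\]
The \emph{unweighted} case is $w_v=1$ for all $v$.

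\begin{definition}
A fraction $\xi\in K$ is \emph{of type $c>0$} if
\[
\|s\|\,\|s\xi-t\|\ge c\qquad\text{for all } s,t\in\OO\text{ with } s\ne0 \text{ and } s\xi\neq t.
\]
\end{definition}

This is the finite version of the usual notion of a badly approximable vector over $K$, see \cite{EGL,KL} and, for weights, \cite{AGGL}. Zaremba's conjecture for $(K,w)$ asks for a constant $c>0$ such that every nonzero $q\in\OO$ has a numerator $p$, with $p\OO+q\OO=\OO$, for which $p/q$ is of type $c$. For $K=\Q$ it is the original conjecture.

We call $w$ \emph{balanced} if there is a set $I$ of places with $\sum_{v\in I}d_vw_v=d/2$.

\begin{theorem}[Every denominator]\label{thm:all}
Zaremba's conjecture holds for $(K,w)$ whenever $w$ is balanced, with a constant depending only on $K$. In particular:
\begin{enumerate}
\item the unweighted conjecture holds if $4\mid d$, or if $d$ is even and $K$ has a real place;
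\item the conjecture holds for some weight over every number field other than $\Q$ and the imaginary quadratic fields.
\end{enumerate}
\end{theorem}

The proof is short: the numerator is a well chosen unit. The critical role of one half of the places already appears, for another purpose, in the work of M. Einsiedler, A. Ghosh and B. Lytle \cite{EGL}.

Our second result needs no assumption on the field, and takes most of the paper.

\begin{theorem}[Almost every denominator]\label{thm:almost}
Let $K$ be any number field and consider the unweighted case. There is $\kappa>0$ such that, for each $\eps>0$, there is $c>0$ with the following property. For all but $O(X^{1-\kappa})$ of the nonzero principal ideals $q\OO$ of norm at most $X$, there are at least $\Nm(q)^{1-\eps}$ classes $p\in(\OO/q\OO)^\times$ such that $p/q$ is of type $c$.
\end{theorem}

For Gauss lattices the two theorems read as follows.

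\begin{corollary}\label{cor:gauss}
There are positive constants $M,\kappa,c$ such that:
\begin{enumerate}
\item all but $O(X^{1-\kappa})$ of the Gaussian integers $q$ with $|q|^2\le X$ are denominators of reduced fractions whose Hurwitz partial quotients, and whose ratios $q_{n+1}/q_n$ in \eqref{eq:ch}, have modulus at most $M$;
\item for every nonzero $q\in\Z[i]$ there is $U\in\GL(2,\Z[i])$ such that $|s|_\infty|q^{-1}Us-t|_\infty\ge c$ for all $s,t\in\Z[i]^2$ with $s\neq0$ and $Us\ne qt$.
\end{enumerate}
\end{corollary}

We have not been able to remove the exceptions in (1). Thus the conjecture of \cite{GHS} is not proved here.

The general scheme of the proof of Theorem \ref{thm:almost} comes from \cite{BK}: one applies the circle method to a product of sets of matrices of very different sizes. With several places, the denominators must in addition grow at the same rate at all places, up to a bounded factor. We therefore do not work with all the words in a fixed alphabet, and we replace the thermodynamic formalism by two direct estimates. The first uses the multiplicity argument of P. Sarnak and X. Xue \cite{SX}. The second uses L. H\"ormander's bound for oscillatory integral operators, as is done in the fractal uncertainty principle.
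\smallskip

After some preliminaries, we prove Theorem \ref{thm:all} in Section \ref{sec:units}, where we also deduce the corollary. Sections \ref{sec:words} and \ref{sec:random} construct a random fraction of bounded type. Section \ref{sec:decay} contains the two estimates, and Section \ref{sec:circle} completes the proof of Theorem \ref{thm:almost}. A few questions are gathered at the end.

\section{Preliminaries}
\subsection{Notations}
\begin{itemize}
\item For $z\in V$, $|z|=\max_v|z_v|$ and $\Nm(z)=\prod_v|z_v|^{d_v}$. On $V^2$ we use the maximum of the two norms. We have $\Nm(z)\le\|z\|^d$, so nonzero integers satisfy $\|z\|\ge1$ and $|z|\ge1$.
\item $z\approx T$ means that $T\ll|z_v|\ll T$ at every place.
\item $e(z)=\exp(2\pi i\operatorname{Tr}z)$, $\DD$ is the inverse different, and $\T=V/\DD$ is the dual group of $\OO$. The dual Haar measures $dz$ and $d\theta$ on $V$ give mass $1$ to $V/\OO$ and to $\T$.
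\item $\Pri$ is the set of pairs in $\OO^2$ generating the unit ideal. For a rational integer $m\ge1$, $\Pri(m)$ is the analogous subset of $(\OO/m\OO)^2$.
\item $\Gamma=\SL(2,\OO)$ and $G_m=\SL(2,\OO/m\OO)$.
\item Near $1$, a unitary character of $V^\times$ can be written $\chi(z)=\prod_v\exp(i\Re(\lambda_v\log z_v))$ with $\lambda_v\in K_v$. We put $|\chi|=1+\max_v|\lambda_v|$. The set $\{|\chi|\le T\}$ has Haar measure $O(T^d)$.
\end{itemize}
By Dirichlet's unit theorem there is $\Lambda=\Lambda(K)\ge1$ with the following property. If $z\in V^\times$ and if the positive numbers $T_v$ satisfy $\prod_vT_v^{d_v}=\Nm(z)$, then some unit $u$ satisfies
\begin{equation}\label{eq:unit}
\Lambda^{-1}T_v\le|u_vz_v|\le\Lambda T_v\qquad\text{for all }v.
\end{equation}

\subsection{Counting integers}
\begin{lemma}\label{lem:box}
A nonzero ideal $\mathfrak a$ has $O(1+\prod_vT_v^{d_v}/\Nm\mathfrak a)$ elements in the box $\{|z_v|\le T_v\}$.
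\end{lemma}
\begin{proof}
Cover the box by $O(\lambda^{-d})$ translates of its image under the homothety of ratio $\lambda\le1$. If $(2\lambda)^d\prod_vT_v^{d_v}<\Nm\mathfrak a$, each translate contains at most one element of $\mathfrak a$.
\end{proof}

\begin{lemma}\label{lem:coprime}
If $f$ is continuous with compact support on $V^2$ and $\bv\in\Pri(m)$, then
\[
\lim_{H\to\infty}H^{-2d}\sum_{\bu\in\Pri,\ \bu\equiv\bv\,(m)}f(\bu/H)=\frac{1}{\zeta_K(2)\,\#\Pri(m)}\int f .
\]
\end{lemma}
\begin{proof}
Use M\"obius inversion over the ideals $\mathfrak a$ prime to $m$ that divide $\bu\ne0$. Only ideals of norm $O(H^d)$ occur, so by Lemma \ref{lem:box} the term of index $\mathfrak a$ is $O(\Nm\mathfrak a^{-2})$. We can therefore pass to the limit term by term. The limit does not depend on $\bv$, and it equals $\zeta_K(2)^{-1}\int f$ when $m=1$.
\end{proof}

\subsection{Three known estimates}
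The first is the upper bound contained in the uniform count of lattice points in congruence classes, see \cite[Section 5]{GN} and \cite[Section 3]{NS}. The norm ball of radius $T$ in $\SL(2,V)$ has volume $O(T^{2d})$.

\begin{proposition}\label{prop:count}
There is $\kappa_0=\kappa_0(K)>0$ such that, uniformly in $m\ge 1$, $T\ge1$ and $g\in G_m$, the number of $\gamma\in\Gamma$ congruent to $g$ whose entries satisfy $|\cdot|\le T$ is $O(T^{2d}/\#G_m+T^{2d-\kappa_0})$.
\end{proposition}

The second is H\"ormander's theorem \cite{Ho} for the phase $\Re(\lambda\log(1+yx))$. Its mixed Hessian is uniformly nondegenerate for $|\lambda|=1$, since $\partial_x\partial_y\log(1+yx)=(1+yx)^{-2}$.

\begin{proposition}\label{prop:hormander}
Let $D_1,D_2$ be two discs centered at $0$, both in $\R$ or both in $\C$, whose radii have product at most $1/4$. For $\lambda$ in the same field, the operator $L^2(D_1)\to L^2(D_2)$ with kernel $\exp(i\Re(\lambda\log(1+yx)))$ has norm $O((1+|\lambda|)^{-1/2})$.
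\end{proposition}

The third is the large sieve inequality.

\begin{lemma}\label{lem:sieve}
Let $Z\ge 1$, let $\Phi(\alpha)=\sum c_\bh e(\alpha\cdot\bh)$ with $\bh\in\OO^2$ and $|\bh|\ll Z$, and let $\nu$ be a positive measure on $\T^2$. Then
\[
\int|\Phi|^2d\nu\ll Z^{2d}\,\sup_\alpha\nu(B(\alpha,1/Z))\sum|c_\bh|^2 .
\]
\end{lemma}
\begin{proof}
A smooth cutoff in $\bh$ gives $\Phi=\Phi*\Theta$ with $|\Theta(\alpha)|\ll Z^{2d}(1+Z\operatorname{dist}(\alpha,0))^{-2d-1}$. Hence $|\Phi|^2\ll|\Phi|^2*|\Theta|$. Integrate against $\nu$ and use Parseval's identity.
\end{proof}

\section{Proof of Theorem \ref{thm:all}, units as numerators}\label{sec:units}

Let $I$ be a set of places with $\sum_{v\in I}d_vw_v=d/2$. Let $q\in\OO$ be nonzero and put $T=\Nm(q)^{1/d}$. Define $T_v=T^{-2w_v}$ for $v\in I$ and $T_v=1$ for $v\notin I$. Then $\prod_vT_v^{d_v}=\Nm(1/q)$. By \eqref{eq:unit} there is a unit $p$ such that $\xi=p/q$ satisfies
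\[
|\xi_v|\le\Lambda T^{-2w_v}\quad(v\in I),\qquad \Lambda^{-1}\le|\xi_v|\le\Lambda\quad(v\notin I).
\]
We show that $\xi$ is of type $(1+\Lambda)^{-2}$.

Let $s,t\in\OO$ with $s\ne0$ and $z=s\xi-t\ne0$. Put $\alpha=\|s\|\ge1$ and $\beta=\|z\|$. We may assume $\alpha\beta\le1$, so that $\beta\le\alpha$. Since $qz$ is a nonzero integer, $\beta\ge1/T$. Hence $\alpha T^{-2}\le\alpha\beta^2\le\beta$.

\emph{Case 1: $t\ne0$.} From $t=s\xi-z$ we get $|t_v|\le(1+\Lambda)\beta^{w_v}$ for $v\in I$ and $|t_v|\le(1+\Lambda)\alpha^{w_v}$ for $v\notin I$. Therefore
\[
1\le\Nm(t)\le(1+\Lambda)^d(\alpha\beta)^{d/2}.
\]

\emph{Case 2: $t=0$.} Now $s=z/\xi$, so $|s_v|\le\Lambda\beta^{w_v}$ for $v\notin I$, while $|s_v|\le\alpha^{w_v}$ for $v\in I$. Therefore $1\le\Nm(s)\le\Lambda^d(\alpha\beta)^{d/2}$.

In both cases $\alpha\beta\ge(1+\Lambda)^{-2}$.

It remains to check (1) and (2). If $K$ has a real place, the sums $\sum_{v\in I}d_v$ take every value from $0$ to $d$. If $K$ is totally complex, they take every even value. This gives (1). A field with at least two infinite places clearly has a balanced weight, which gives (2). \qed

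\begin{remark}
For a real quadratic field with fundamental unit $u>1$ one can take $\Lambda=\sqrt u$. Over $\Q(\sqrt5)$, every denominator thus has an unweighted fraction of type $1/6$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:gauss} from the two theorems]
Let $\xi\in\Q(i)$ be of type $c$. By \eqref{eq:ch}, $|q_{n+1}/q_n|\le 2/c$. Now let $p_n/q_n$, $a_n$ and $\xi_n$ denote the Hurwitz convergents, partial quotients and complete quotients. We have $|q_n|\,|q_n\xi-p_n|=|\xi_{n+1}+q_{n-1}/q_n|^{-1}$ and $|\xi_{n+1}-a_{n+1}|<1$. Also $|q_{n-1}|<|q_n|$ by Hurwitz's theorem. So $|a_{n+1}|\le2+1/c$, and (1) follows from Theorem \ref{thm:almost}.

For (2), apply Theorem \ref{thm:all} to $\Q(\zeta_8)$, whose ring of integers is free of rank two over $\Z[i]$. Let $U$ be the matrix of multiplication by the unit $p$.
\end{proof}

\section{Letters and words}\label{sec:words}
From now on all weights equal $1$. For $\gamma=\left(\begin{smallmatrix}a&b\\a'&b'\end{smallmatrix}\right)\in\Gamma$ with $a\ne0$, put
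\[
a(\gamma)=a,\qquad x(\gamma)=a'/a,\qquad y(\gamma)=b/a .
\]
Then $b'=a(xy+a^{-2})$. With obvious notation, matrix multiplication gives
\begin{equation}\label{eq:prod}
\begin{gathered}
a(\gamma_1\gamma_2)=a_1a_2(1+y_1x_2),\\
x(\gamma_1\gamma_2)=x_1+\frac{x_2}{a_1^2(1+y_1x_2)},\qquad
y(\gamma_1\gamma_2)=y_2+\frac{y_1}{a_2^2(1+y_1x_2)}.
\end{gathered}
\end{equation}

Fix $\rho\ge1$ such that every point of $V$ is within $\rho$ of $\OO$, and put $\sigma=1/(40\rho)$.

\begin{definition}
A \emph{letter} is a matrix of $\Gamma$ with $|x|\le\sigma$, $|y|\le\rho$ and $|a_v|\ge10$ for all $v$. A \emph{word} is a matrix which is a nonempty product of letters.
\end{definition}

Every $(a,a')\in\Pri$ with all $|a_v|\ge10$ and $|a'/a|\le\sigma$ is the first column of a letter, because $y$ can be changed by any element of $\OO$. By induction on \eqref{eq:prod}, words satisfy $|x|\le2\sigma$, $|y|\le2\rho$ and $|a_v|\geq10$. In particular $|y_1x_2|\le1/10$ for any two words.

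\begin{lemma}\label{lem:sep}
\begin{enumerate}
\item Only $O(1)$ words have a given first column, or a given first row.
\item Among the words with $a\approx T$, only $O(1)$ have $x$ in a given ball of radius $O(T^{-2})$. The same holds for $y$.
\item A word has only $O(1)$ factorizations $\gamma_1\gamma_2$ into two words with $a(\gamma_1)\approx T$.
\end{enumerate}
The bounds depend only on $K$ and on the constants in the hypotheses.
\end{lemma}
\begin{proof}
The first column determines $y$ modulo $\OO$, and $y$ is bounded. The case of rows is symmetric. This gives (1). Two distinct values of $x$ with $a\approx T$ are at distance $\gg T^{-2}$. A value of $x$ determines the first column up to a unit which is bounded at all places. This gives (2), and (3) follows because $x(\gamma_1\gamma_2)=x_1+O(T^{-2})$.
\end{proof}

\begin{lemma}\label{lem:type}
Let $\gamma=\ell_1\cdots\ell_n$ be a product of letters with $|a(\ell_j)|\le D$. Suppose that each prefix $\ell_1\cdots\ell_j$ satisfies $|a|\le D|a_v|$ for all $v$. Then $\xi=x(\gamma)$ is of type $c$, where $c>0$ depends only on $K$ and $D$.
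\end{lemma}
\begin{proof}
Let $(a_j,a_j')$ and $(b_j,b_j')$ be the columns of the $j$-th prefix, $0\le j\le n$, and put $T_j=|a_j|$. Then $T_0=1$, $T_{j+1}\ll T_j$ and $|b_j|\ll T_j$. By \eqref{eq:prod}, $|a_j\xi-a_j'|\ll1/T_j$. The same bound holds for
\[
b_j\xi-b_j'=(b_j/a_j)(a_j\xi-a_j')-1/a_j .
\]
Let $s\ne0$ and $t$ be integers with $z=s\xi-t\ne0$ and $|s||z|\le1$. Put $T=(|s|/|z|)^{1/2}$. Since $a_nz$ is a nonzero integer, $1\le T\le1/|z|\le T_n$. So there is $j$ with $T\le T_j\ll T$. The two integers
\[
sa_j'-ta_j=a_jz-s(a_j\xi-a_j'),\qquad sb_j'-tb_j=b_jz-s(b_j\xi-b_j')
\]
are not both zero. Hence $1\ll T|z|+|s|/T=2(|s||z|)^{1/2}$.
\end{proof}

Let $W$ be large. A sequence of letters, possibly empty, is \emph{regular} if each prefix satisfies
\[
W^j/2\le|a(\ell_1\cdots\ell_j)_v|\le2W^j\qquad\text{for all }v.
\]
A \emph{continuation of length $l$} of a regular sequence is a product of $l$ letters that can be appended to it without destroying regularity. By \eqref{eq:prod} it satisfies
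\begin{equation}\label{eq:size}
W^l/5\le|a_v|\le5W^l\qquad\text{for all }v.
\end{equation}

\begin{lemma}\label{lem:many}
Let $\delta>0$. If $W$ is large enough, every regular sequence has at least $W^{(2d-\delta)l}$ distinct continuations of length $l$, for each $l\ge1$.
\end{lemma}
\begin{proof}
Suppose that a regular sequence of length $j$ has $|a_v|=\vartheta_vW^j$. By \eqref{eq:prod}, we can append any letter with $0.6W\le\vartheta_v|a_v|\le1.8W$ for all $v$. Divide by $W$ the region allowed for its first column. As $\vartheta_v\in[1/2,2]$, the result contains one of finitely many fixed nonempty open sets. By Lemma \ref{lem:coprime} there are $\gg W^{2d}$ such letters. By Lemma \ref{lem:sep}(3) and \eqref{eq:size}, each step multiplies the number of distinct continuations by at least $c_1W^{2d}$, where $c_1>0$ depends only on $K$. Take $W^\delta\ge1/c_1$.
\end{proof}

\section{A random fraction of bounded type}\label{sec:random}
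\subsection{The parameters}
Put
\[
A=4d+2,\qquad B=\max(A,3d/\kappa_0),\qquad k=32A,\qquad \eta=\frac1{200kB}.
\]
These numbers depend only on $K$. Let $\delta=\min(\eta/10,\eps/5)$, and fix $W\ge1/\sigma$ as in Lemma \ref{lem:many}. We shall next choose a function $f$, then a large number $H$, and finally let an integer $L$ tend to infinity. We put
\[
N=HW^L,\qquad R=N^\eta,\qquad Y=W^{\lfloor L/5\rfloor},\qquad Z=N/Y .
\]
Implied constants may depend on $K,\delta,W,f$, but never on $L$. They do not depend on $H$ unless we say so.

Call $q\in\OO$ a \emph{target} if $N/\Lambda\le|q_v|\le\Lambda WN$ for all $v$. By \eqref{eq:unit}, every principal ideal with norm between $N^d$ and $(WN)^d$ is generated by a target.

\subsection{The blocks}
Let $J$ be the largest integer with $k2^{J+1}\le L/10$, so that $2^J>L/(40k)$. We define lengths $l_1,\dots,l_n$. The list begins with $1,2,4,\dots,2^J$, each repeated $k$ times in a row. It ends with two more terms, chosen so that
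\[
l_1+\dots+l_{n-1}=\lfloor L/5\rfloor,\qquad l_1+\dots+l_n=L .
\]
Thus $n\ll\log L$ and $\sum_i1/l_i\ll1$.

We choose sets $\BB_i$ and elements $\gamma_i^*\in\BB_i$ inductively. Apply the pigeonhole principle to the continuations of length $l_i$ of the regular sequence $\gamma_1^*\cdots\gamma_{i-1}^*$. We obtain a subset $\BB_i$ on which $x$, $y$ and each $\log|a_v|$ vary by at most $1/l_i$, and such that
\begin{equation}\label{eq:block}
\#\BB_i\gg l_i^{-3d}W^{(2d-\delta)l_i}\gg W^{(2d-2\delta)l_i}.
\end{equation}
We take any $\gamma_i^*\in\BB_i$.

Let the $\gamma_i$ be independent and uniformly distributed in $\BB_i$, and put $\gamma=\gamma_1\cdots\gamma_n$. This is a product of $L$ letters.

\begin{lemma}\label{lem:step}
For every $j\le L$, the product of the first $j$ letters of $\gamma$ satisfies $a\approx W^j$.
\end{lemma}
\begin{proof}
By \eqref{eq:prod} and \eqref{eq:size}, it is enough to treat $\gamma_1\cdots\gamma_i$. We have
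\[
a(\gamma_1\cdots\gamma_i)=\prod_{h\le i}a(\gamma_h)\prod_{h<i}\big(1+y(\gamma_1\cdots\gamma_h)x(\gamma_{h+1})\big),
\]
and $y(\gamma_1\cdots\gamma_h)=y(\gamma_h)+O(W^{-2l_h})$. So replacing every $\gamma_h$ by $\gamma_h^*$ changes $\log|a_v|$ by $O(\sum_h1/l_h)=O(1)$. The sequence $\gamma_1^*\cdots\gamma_i^*$ is regular.
\end{proof}

\subsection{The last letter}
Let $f\ge0$ be smooth, of integral $1$, with compact support in
\[
\{(z,z')\in V^\times\times V:|z'/z|<\sigma\}.
\]
Choose $\bu\in\Pri$ independently of the $\gamma_i$, with probability proportional to $f(\bu/H)$. For large $H$, $\bu$ is the first column of a letter $\ell$. Define the column vector
\[
(Q,P)=\gamma\bu .
\]
By Lemmas \ref{lem:type} and \ref{lem:step}, the reduced fraction $P/Q=x(\gamma\ell)$ is always of type $c$, where $c>0$ may depend on $H$ but not on $L$.

With $(z,z')=\bu/H$ we have
\begin{equation}\label{eq:Q}
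Q/N=W^{-L}a(\gamma)\,\big(z+y(\gamma)z'\big).
\end{equation}
Let $\varphi$ be the density that the right side would have if $(z,z')$ had the continuous density $f$. The pair $(W^{-L}a(\gamma),y(\gamma))$ stays in a fixed compact subset of $V^\times\times V$. Hence $Q/N$ and the support of $\varphi$ lie in a fixed compact set $\mathcal K\subset V^\times$, and each derivative of $\varphi$ is $O(1)$. We choose $f$ positive at $(z,0)$ for all $z$ in a large enough compact subset of $V^\times$. By compactness there is then $c_0>0$, independent of $H$ and $L$, such that
\begin{equation}\label{eq:c0}
\varphi(q/N)\ge c_0\qquad\text{for every target }q.
\end{equation}

Let $\bg$ be the first row of $\gamma_1\cdots\gamma_{n-1}$ and let $\bh=\gamma_n\bu$. These vectors are independent, and
\[
Q=\bg\cdot\bh,\qquad \bg\in\Pri,\qquad g_1\approx Y,\qquad|\bg|\ll Y,\qquad|\bh|\ll Z .
\]

\begin{lemma}\label{lem:atoms}
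With constants depending on $H$, the vectors $\bg$, $\bh$ and $(Q,P)$ take any given value with respective probabilities
\[
O(Y^{-2d}N^\delta),\qquad O(Z^{-2d}N^{2\delta}),\qquad O(N^{-2d+3\delta}).
\]
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:sep} and \ref{lem:step}, each vector determines the blocks it involves up to $O(1)^n=L^{O(1)}$ choices. Now use \eqref{eq:block}.
\end{proof}

\section{Decay of characters}\label{sec:decay}
Let $\HH_m$ be the space of functions on $\Pri(m)$ orthogonal to all those defined modulo a proper rational divisor of $m$. Thus $\HH_1=\C$. By the Chinese remainder theorem, $\HH_m$ is the tensor product of the $\HH_{p^j}$ with $p^j\,\|\,m$, and the space of functions on $\Pri(r)$ is the orthogonal sum of the $\HH_m$ with $m\mid r$. Let $\pi_m$ be the natural unitary representation of $G_m$, and of $\Gamma$, on $\HH_m$.

The next lemma is a version of a classical bound of Frobenius.

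\begin{lemma}\label{lem:frob}
Every irreducible subrepresentation of $\pi_m$ has dimension $\gg m^{1/2}$.
\end{lemma}
\begin{proof}
By the tensor product decomposition, it is enough to obtain the lower bound $p^j/8$ when $m=p^j$.

Suppose that all the matrices $\left(\begin{smallmatrix}1&p^{j-1}h\\0&1\end{smallmatrix}\right)$, $h\in\OO$, act trivially on the subrepresentation. So do their conjugates. If $j=1$, these generate $G_p$, and all functions in the subrepresentation are constant. If $j\ge2$, such a function satisfies $F(\bv+p^{j-1}h\bv')=F(\bv)$ whenever $\det(\bv,\bv')\equiv1\pmod p$. Using this with $\bv'$ and then with $\bv'+\bv$, we see that $F$ is defined modulo $p^{j-1}$. Both conclusions contradict the definition of $\HH_m$.

Hence the upper unipotent subgroup acts with at least one character of order $p^j$. Conjugating by $\operatorname{diag}(t,t^{-1})$, $t\in(\Z/p^j\Z)^\times$, raises it to the power $t^2$. This produces at least $p^j/8$ distinct characters.
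\end{proof}

\begin{proposition}\label{prop:decay}
Let $\chi$ be a character of $V^\times$ and suppose that $C=m|\chi|\le R^3$. For every value of $\bu$,
\[
\big\|\,\E\big(\chi(Q)\,\pi_m(\gamma)\mid\bu\big)\big\|_{\mathrm{op}}\ll C^{-A}.
\]
\end{proposition}
\begin{proof}
We may assume $C>W$. For large $L$ we have $R^{3B}\le W^{2^J}$. So there is $j\le J$ such that $T=W^{2^j}$ satisfies $C^B\le T\le C^{2B}$. Fix all the blocks except the $k$ consecutive ones of length $2^j$, and rename these $\gamma_1,\dots,\gamma_k$. Expand $Q$ as in the proof of Lemma \ref{lem:step}, and replace the $y$ of the prefix ending with $\gamma_i$ by $y_i=y(\gamma_i)$. We get
\[
\chi(Q)=\prod_{i=1}^kf_i(\gamma_i)\prod_{i=1}^{k-1}\chi(1+y_ix_{i+1})+O(|\chi|T^{-2}),
\]
where $|f_i|=1$. The error is $O(C^{-A})$. It remains to bound the operator
\[
\mathcal M=\E\Big(\prod_if_i(\gamma_i)\prod_i\chi(1+y_ix_{i+1})\ \pi_m(\gamma_1)\cdots\pi_m(\gamma_k)\Big).
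\]

\emph{Case 1: $m\ge C^{1/2}$.} Fix the blocks of even index. The conditional expectation is a product of unitary operators and of $k/2$ operators $\sum_{g\in G_m}\mu(g)\pi_m(g)$. Here $|\mu|$ is at most the law modulo $m$ of a block of odd index. Since $T^{\kappa_0}\ge m^{3d}\ge\#G_m$, Proposition \ref{prop:count} and \eqref{eq:block} give $|\mu(g)|\ll T^{2\delta}/\#G_m$. On an irreducible subrepresentation $\pi$, the Plancherel formula and Lemma \ref{lem:frob} give
\[
\Big\|\sum_g\mu(g)\pi(g)\Big\|_{\mathrm{op}}^2\le\frac{\#G_m}{\dim\pi}\sum_g|\mu(g)|^2\ll T^{2\delta}m^{-1/2}\le C^{4B\delta-1/4}\le C^{-1/8}.
\]
Hence $\|\mathcal M\|_{\mathrm{op}}\ll C^{-k/32}=C^{-A}$.

\emph{Case 2: $|\chi|\ge C^{1/2}$.} Equip the blocks with their uniform probabilities. Let $\mathcal T_i:L^2(\BB_{i+1})\to L^2(\BB_i)$ be the operator with kernel $\chi(1+y_ix_{i+1})$. It has the same norm on $\HH_m$-valued functions, and on these multiplication by $f_i(\gamma_i)\pi_m(\gamma_i)$ is unitary. Therefore $\|\mathcal M\|_{\mathrm{op}}\le\prod_i\|\mathcal T_i\|_{\mathrm{op}}$.

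Let $F\in L^2(\BB_{i+1})$ and $F'\in L^2(\BB_i)$ have norm $1$. Spread each mass $F(\gamma)/\#\BB_{i+1}$ uniformly over the ball $B(x(\gamma),T^{-2})$, and do the same with $F'$ and $y$. By Lemma \ref{lem:sep}(2) these balls have bounded overlap. By \eqref{eq:block} we obtain two functions of norm $O(T^\delta)$ in $L^2(V)$, supported in $|x|\le3\sigma$ and $|y|\le3\rho$.

This operation changes $\langle\mathcal T_iF,F'\rangle$ by $O(|\chi|T^{-2})$. The kernel $\chi(1+yx)$ on these two polydiscs is a tensor product over the places. By Proposition \ref{prop:hormander}, it defines an operator of norm $O(|\chi|^{-1/2})$. Thus
\[
\|\mathcal T_i\|_{\mathrm{op}}\ll T^{2\delta}|\chi|^{-1/2}+|\chi|T^{-2}\ll C^{-1/8},
\]
and $\|\mathcal M\|_{\mathrm{op}}\ll C^{-(k-1)/8}\le C^{-A}$.
\end{proof}

\section{The circle method, proof of Theorem \ref{thm:almost}}\label{sec:circle}
Put $S(\theta)=\E\,e(\theta Q)$, so that $\PP(Q=q)=\int_\T S(\theta)e(-\theta q)\,d\theta$. Fix a smooth even function $\psi:V\to[0,1]$, equal to $1$ for $|\theta|\le1$ and to $0$ for $|\theta|\ge2$. Define
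\[
\Psi(\theta)=\sum_\tau\psi\big(N(\theta-\tau)/R\big),\qquad M(q)=\int_\T\Psi(\theta)S(\theta)e(-\theta q)\,d\theta,
\]
where $\tau$ runs over the points of $K$ whose order in $\T$ is at most $R$. These points are at mutual distance $\gg R^{-2}$, so $0\le\Psi\le1$ for large $L$. The number $M(q)$ is real.

\subsection{Major arcs}
\begin{proposition}\label{prop:major}
If $H$ is large enough, then $M(q)\ge N^{-d-\delta}$ for all large $L$ and all targets $q$.
\end{proposition}
\begin{proof}
\emph{Step 1: passage to multiplicative characters.} Put $\Omega(z)=\int_V\psi(\theta/R)e(\theta z)\,d\theta$. This is an approximate identity at scale $1/R$. With $\tau$ now running modulo $\DD$,
\[
N^dM(q)=\sum_\tau\E\Big(e(\tau(Q-q))\,\Omega\big((Q-q)/N\big)\Big).
\]
Multiply $\Omega(z-q/N)$ by a fixed smooth function with compact support in $V^\times$ and equal to $1$ on $\mathcal K$. Fourier inversion on $V^\times$ and integration by parts give
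\[
\Omega(z-q/N)=\int\omega(\chi)\chi(z)\,d\chi\quad(z\in\mathcal K),\qquad\omega(\chi)\ll_j(1+|\chi|/R)^{-j}
\]
for every $j\ge0$. There are at most $R^{d+1}$ points $\tau$. Taking $j$ large, we get
\begin{equation}\label{eq:mellin}
N^dM(q)=\int_{|\chi|\le R^2}\omega(\chi)\Sigma(\chi)\,d\chi+O(N^{-1}),
\end{equation}
where $\Sigma(\chi)=\sum_\tau\E\big(\chi(Q/N)\,e(\tau(Q-q))\big)$.

\emph{Step 2: the singular series.} Let $F_{\chi,m}$ be the orthogonal projection on $\HH_m$ of the function
\[
\bv\longmapsto\#\Pri(m)\ \E\big(\chi(Q/N)\,1_{\gamma\bu\equiv\bv\,(m)}\big).
\]
The sup norm is at most the $\ell^2$ norm, and $\#\Pri(m)\le m^{2d}$. So Proposition \ref{prop:decay} gives
\begin{equation}\label{eq:F}
\|F_{\chi,m}\|_\infty\ll m^{2d}(m|\chi|)^{-A}\qquad(m\le R,\ |\chi|\le R^2).
\end{equation}
For $F\in\HH_m$ and $m\mid r$, let $E_r[F]$ be the sum, over the $\tau\in\T$ of order $r$, of the mean of $F(\bv)e(\tau(v_1-q))$ on $\Pri(r)$. Then
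\[
\Sigma(\chi)=\sum_{r\le R}\sum_{m\mid r}E_r[F_{\chi,m}].
\]
If $p^2\mid r$ and $m\mid r/p$, translating $v_1$ by $(r/p)\OO$ shows that $E_r[F]=0$. In the remaining terms $r/m$ is squarefree and prime to $m$. By the Chinese remainder theorem,
\[
\Sigma(\chi)=\sum_{m\le R}E_m[F_{\chi,m}]\sum_{r\le R/m,\ (r,m)=1}E_r[1].
\]
The function $r\mapsto E_r[1]$ is multiplicative and supported on squarefree integers. A direct count gives
\[
1+E_p[1]=\SSS_p:=\prod_{\mathfrak p\mid p}(1-\Nm\mathfrak p^{-2})^{-1}\prod_{\mathfrak p\mid p,\ \mathfrak p\mid q}(1-\Nm\mathfrak p^{-1}).
\]
Thus $\SSS_p\ge2^{-d}$, and $\SSS=\prod_p\SSS_p\ge N^{-o(1)}$. Moreover $E_p[1]\ll p^{-1}$, and $E_p[1]\ll p^{-2}$ if $p\nmid\Nm(q)$. It follows that $\sum_r r^{1/2}|E_r[1]|\le N^{o(1)}$. The inner sum above is therefore
\[
\SSS\prod_{p\mid m}\SSS_p^{-1}+O\big((m/R)^{1/2}N^{o(1)}\big).
\]
This is $O(m^d\SSS)$, and it is $(1+o(1))\SSS$ for $m=1$. Since $|E_m[F]|\le m^d\|F\|_\infty$, we obtain, uniformly in $q$ and $\chi$,
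\begin{equation}\label{eq:sigma}
\Sigma(\chi)/\SSS=(1+o(1))F_{\chi,1}+O\Big(\sum_{2\le m\le R}m^{2d}\|F_{\chi,m}\|_\infty\Big).
\end{equation}

\emph{Step 3: the choice of $H$.} Put $\widehat\varphi(\chi)=\int\varphi(z)\chi(z)\,dz$. By smoothness, $\widehat\varphi(\chi)\ll|\chi|^{-A}$. Consider
\[
\mathcal E=\int_{|\chi|\le R^2}\Big(|F_{\chi,1}-\widehat\varphi(\chi)|+\sum_{2\le m\le R}m^{2d}\|F_{\chi,m}\|_\infty\Big)d\chi .
\]
By \eqref{eq:F} and the value of $A$, the terms are dominated by a constant times the integrable function $m^{-2}|\chi|^{-A}$. So those with $m|\chi|>C_1$ contribute as little as we wish if $C_1$ is large, independently of $H$ and $L$.

For the terms with $m|\chi|\le C_1$, fix $\gamma$ and apply Lemma \ref{lem:coprime} to the average over $\bu$, using \eqref{eq:Q}. The test functions that occur form a relatively compact family with a common support, and $\gamma$ permutes $\Pri(m)$. Hence these terms tend to $0$ as $H\to\infty$, uniformly in $L$. Thus $\mathcal E$ is as small as we wish once $H$ is large.

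Finally,
\[
\int\omega(\chi)\widehat\varphi(\chi)\,d\chi=\int\varphi(z)\Omega(z-q/N)\,dz=\varphi(q/N)+O(1/R).
\]
By \eqref{eq:mellin} and \eqref{eq:sigma}, $N^dM(q)/\SSS=\varphi(q/N)+O(\mathcal E)+o(1)$. By \eqref{eq:c0}, this is at least $c_0/2$ for a suitable $H$ and all large $L$. Since $\SSS\ge N^{-o(1)}$, the proposition follows.
\end{proof}

We now fix $H$ and allow all constants to depend on it.

\subsection{Minor arcs}
\begin{proposition}\label{prop:minor}
Let $\mathfrak m=\{\theta\in\T:\Psi(\theta)\ne1\}$. Then
\[
\int_{\mathfrak m}|S|^2\,d\theta\ll N^{3\delta-d}R^{-1}.
\]
\end{proposition}
\begin{proof}
Let $\mathcal G$ be the set of values of $\bg$, and put $\Phi(\alpha)=\E\,e(\alpha\cdot\bh)$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:atoms},
\[
|S(\theta)|^2\ll N^\delta Y^{-2d}\sum_{\bg\in\mathcal G}|\Phi(\theta\bg)|^2 .
\]
Let $\nu$ be the image in $\T^2$, under $(\theta,\bg)\mapsto\theta\bg$, of the product of $d\theta$ on $\mathfrak m$ and the counting measure on $\mathcal G$. By Lemmas \ref{lem:sieve} and \ref{lem:atoms},
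\[
\int_{\mathfrak m}|S|^2d\theta\ll N^{3\delta}Y^{-2d}\sup_{\mathcal U}\nu(\mathcal U),
\]
where $\mathcal U$ runs over the balls of radius $1/Z$. So it is enough to prove two facts about such a ball.

\emph{1. Each $\bg$ contributes $O(N^{-d})$ to $\nu(\mathcal U)$.} Suppose that $\theta\bg$ and $\theta'\bg$ are in $\mathcal U$. Lifting to $V$, we have $(\theta-\theta')\bg=\mathbf k+O(1/Z)$ with $\mathbf k\in\DD^2$. The element $\det(\bg,\mathbf k)$ of $\DD$ is $O(Y/Z)$, hence zero. As $\bg\in\Pri$, we get $\mathbf k\in\DD\bg$. Since $g_1\approx Y$, it follows that $\theta-\theta'\in\DD+O(1/N)$.

\emph{2. Only $O(Y^{2d}/R)$ vectors $\bg$ contribute.} Fix $\bg_0\in\mathcal G$ and a lift $\theta_0$ of a point of $\mathfrak m$, with $\theta_0\bg_0\in\mathcal U$. If $\theta\bg\in\mathcal U$, then $\theta\bg-\theta_0\bg_0\in\DD^2+O(1/Z)$. Take the determinant with $\bg$. The integer $\Delta=\det(\bg,\bg_0)$ satisfies
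\begin{equation}\label{eq:Delta}
|\Delta|\ll Y^2,\qquad|\Delta\theta_0-b|\ll Y^2/N\quad\text{for some }b\in\DD .
\end{equation}
A value of $\Delta$ determines $\bg$ modulo $\OO\bg_0$, hence up to $O(1)$ choices.

For two solutions of \eqref{eq:Delta}, the element $\Delta b'-\Delta'b$ of $\DD$ is $O(Y^4/N)$, hence zero. So all solutions with $\Delta\ne0$ have the same ratio $\tau=b/\Delta$. They belong to the ideal $\mathfrak a=\{h\in\OO:h\tau\in\DD\}$ and satisfy
\[
|\Delta_v|\ll\frac{Y^2}{\max(1,N|(\theta_0-\tau)_v|)}\qquad\text{for all }v.
\]
Since $\theta_0\in\mathfrak m$, either $N|\theta_0-\tau|>R$, or the order of $\tau$ exceeds $R$. In the second case $\Nm\mathfrak a>R$, because $\Nm\mathfrak a\in\mathfrak a$. In both cases, Lemma \ref{lem:box} leaves $O(1+Y^{2d}/R)=O(Y^{2d}/R)$ values of $\Delta$.
\end{proof}

\subsection{End of the proof}
By Parseval's identity and Proposition \ref{prop:minor},
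\[
\sum_{q\in\OO}|\PP(Q=q)-M(q)|^2\ll N^{3\delta-d-\eta}.
\]
With Proposition \ref{prop:major}, this shows that $\PP(Q=q)\ge\frac12N^{-d-\delta}$ for all targets $q$, with $O(N^{d+5\delta-\eta})=O(N^{d-\eta/2})$ exceptions.

For a target which is not exceptional, Lemma \ref{lem:atoms} shows that $P$ takes $\gg N^{d-4\delta}$ values on the event $Q=q$. For large $L$ this is more than $\Nm(q)^{1-\eps}$. These values are prime to $q$. They are distinct modulo $q$, since $|P/q|\le2\sigma<1/2$. All the fractions $P/q$ are of type $c$.

Replacing $q$ by another generator of $q\OO$ does not change the set of fractions. Summing the numbers of exceptions over the $L$ with $(HW^L)^d\le X$, we obtain Theorem \ref{thm:almost} with $\kappa=\eta/(2d)$. \qed

\section{Questions and comments}
\subsection{The remaining fields}
The fractions of Theorem \ref{thm:all} lie very close to the subspace $\{\xi_v=0,\ v\in I\}$ of $V$. Over $\Q(i)$, the natural substitutes for this subspace are the circles of badly approximable numbers, such as $|\xi|^2=3$, see \cite{Hi}. They lead to norm equations $|p|^2=3|q|^2+O(1)$, for which there is no analogue of \eqref{eq:unit}.
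\begin{itemize}
\item Does the unweighted conjecture hold for every denominator when $d\geq 3$ is odd, or when $K$ is totally complex and $d\equiv2\pmod4$?
\end{itemize}

\subsection{Numerators and exceptions}
Theorem \ref{thm:all} produces few numerators, and our exponent $\kappa$ is very small.
\begin{itemize}
\item For a balanced weight, does every large $q$ have $\Nm(q)^{1-\eps}$ numerators of type $c(\eps)$?
\item Can the exceptional set in Theorem \ref{thm:almost} be reduced to $O(X^\eps)$ for every number field?
\end{itemize}

\end{document}
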